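\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{subsection}

\def\lie#1{\mathfrak{#1}}
\def\CC{\mathbb C}
\def\VV{\mathbb V}
\def\endd{\hfill$\diamond$}

\begin{document}
\title{On the Homology of Truncated Heisenberg Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lie algebra $\lie l$ has Hanlon's property M if, for every $N$, the homology of $\lie l\otimes\CC[t]/(t^N)$ is isomorphic to the $N$-th tensor power of the homology of $\lie l$. We prove Hanlon's conjecture that all Heisenberg Lie algebras have this property. As in the realization of truncated Weyl modules by fusion products, we compare the truncation with $N$ distinct evaluation points and reduce the comparison to $\lie{sl}_2$. The resulting rank one statement concerns cohomology with coefficients in an arbitrary representation of $Sp_{2N}$. We prove it by assembling these cohomology groups into a $\mathcal D$-module whose Fourier transform is supported on Kato's exotic nilpotent cone. We also identify one component of the homology with a truncated Weyl module and establish property M for two families of semidirect products.
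\end{abstract}

\maketitle

\section{Introduction}

Hanlon was led to the homology of the truncated current algebras $\lie l[t]_N=\lie l\otimes\CC[t]/(t^N)$ by Macdonald's constant term conjectures \cite{han:cyc}. He observed that, for semisimple $\lie l$, the constant term is an Euler characteristic of this homology, and he predicted the homology itself. One feature of the prediction makes sense for every finite-dimensional Lie algebra. Following \cite{han:nil}, we say that $\lie l$ has \emph{property M} if
\begin{equation*}
H_*(\lie l[t]_N)\cong H_*(\lie l)^{\otimes N}\qquad\text{for all}\qquad N\ge1,
\end{equation*}
as vector spaces graded by homological degree. The right-hand side is the homology of $\lie l\otimes\CC[t]/(f)$ for a polynomial $f$ with $N$ distinct roots. Thus property M says that no new homology appears when the roots collide.

Hanlon conjectured property M for three classes of Lie algebras (see \cite{han:nil,hw}). For semisimple Lie algebras, it is part of the strong Macdonald conjecture, proved by Fishel, Grojnowski, and Teleman \cite{fgt}. For nilradicals of parabolic subalgebras, Kumar showed that it is false in general \cite{kum}. This paper deals with the third class.

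\medskip
\noindent\textbf{Conjecture:} Every Heisenberg Lie algebra has property M.
\medskip

For the three-dimensional Heisenberg algebra, the conjecture predicts total dimension $6^N$. The homology splits into $N+1$ pieces according to the number of central factors in a chain, and Hanlon and Wachs \cite{hw} proved that the first and the last piece have the expected dimension $3^N$. An approach through the spectrum of a Laplacian was pursued in \cite{aa,han:nil}. As far as we know, the conjecture has remained open even for this smallest algebra. Our main result (Theorem \ref{t:main}) proves it for all Heisenberg algebras and all $N$. The isomorphism can be chosen equivariant for the group of symplectic similitudes, and $t^N$ can be replaced by any monic polynomial of degree $N$.

The plan of the proof has a parallel in the work of Fourier, Martins, and Moura \cite{fmm}, who identify certain truncated Weyl modules with fusion products in the sense of \cite{fl}. They obtain one inequality by replacing $t^N$ with $\prod_j(t-a_j)$. For the opposite one, they determine the effect of the truncation inside copies of $\lie{sl}_2[t]_N$. For homology, the first inequality is a semicontinuity statement already known to Hanlon. A Heisenberg algebra contains no copy of $\lie{sl}_2$, but Howe duality \cite{howe} provides an action of $\lie{sl}_2[t]_N$ on the noncentral part of the chain complex. The conjecture then follows from a rank one statement (Theorem \ref{t:rankone}), which is the same for all Heisenberg algebras. The two problems are also directly related: one component of the homology is a truncated Weyl module covered by the main theorem of \cite{fmm} (Proposition \ref{p:weyl}).

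The new step is the proof of the rank one statement. We observe that the Lie algebras involved are the stabilizers along a section, in the style of Kostant and Rallis \cite{kr}, of a representation of $Sp_{2N}$. Their cohomology is therefore a relative de Rham cohomology, and hence a $\mathcal D$-module. For degree reasons, its Fourier transform is supported on the exotic nilpotent cone. Kato's exotic Springer correspondence \cite{kato} then limits the possible composition factors, and none of them allows the cohomology to jump. This use of the Fourier transform in Springer theory goes back to \cite{bry,hk}. The exotic analogue of the Grothendieck--Springer family, which we also use, was studied in \cite{ss}.

Section \ref{s:main} fixes notation and states the results. They are proved in Section \ref{s:pf}, which begins with the facts on $\mathcal D$-modules and the exotic nilpotent cone that we quote. Section \ref{s:further} treats other Lie algebras and discusses the limits of the method.

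\section{The Main Results}\label{s:main}

All vector spaces and varieties are over $\CC$, and an integer $N\ge1$ is fixed. A $\diamond$ closes examples and those statements that are proved later. A \qedsymbol\ placed after a statement means that it is quoted from the literature.

\subsection{Truncated Current Algebras and Their Deformations}

Let $\lie c$ be the affine space of monic polynomials $f=t^N+c_1t^{N-1}+\cdots+c_N$ and let $R=\CC[c_1,\dots,c_N]$ be its coordinate ring. Given $f\in\lie c$ and a finite-dimensional Lie algebra $\lie l$, set
\begin{equation*}
A_f=\CC[t]/(f)\qquad\text{and}\qquad \lie l[t]_f=\lie l\otimes A_f,
\end{equation*}
with bracket $[x\otimes a,y\otimes b]=[x,y]\otimes ab$. For $f=t^N$ we write $\lie l[t]_N$. The algebras $A_f$ are the fibers of the free $R$-module
\begin{equation*}
\mathcal A=R[t]/(t^N+c_1t^{N-1}+\cdots+c_N).
\end{equation*}
If $f$ has distinct roots, evaluation at the roots gives $\lie l[t]_f\cong\lie l^{\oplus N}$. In that case the K\"unneth formula yields
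\begin{equation}\label{e:kunneth}
H_*(\lie l[t]_f)\cong H_*(\lie l)^{\otimes N}.
\end{equation}

Let $\tau:\mathcal A\to R$ be the coefficient of $t^{N-1}$ with respect to the basis $1,t,\dots,t^{N-1}$. We have $\tau(t^{r+s})=0$ for $r+s<N-1$ and $\tau(t^{N-1})=1$, so the form $(a,b)\mapsto\tau(ab)$ is perfect. Denote by $t_0^*,\dots,t_{N-1}^*$ the dual basis. We keep the same notation in each $A_f$.

\subsection{Heisenberg Algebras}

Let $n\ge1$ and let $V$ be a symplectic space with symplectic basis $p_1,\dots,p_n,q_1,\dots,q_n$. The Heisenberg algebra $\lie H_n=V\oplus\CC z$ is defined by $[p_k,q_k]=z$, all other brackets of basis vectors being zero or given by antisymmetry. The group $GSp(V)$ acts on $\lie H_n$ by automorphisms, scaling $z$ by the similitude character.

The Chevalley--Eilenberg complex of $\lie H_n[t]_f$ is the sum of the spaces
\begin{equation*}
C_{i,j}=\Lambda^i(V\otimes A_f)\otimes\Lambda^j(z\otimes A_f),
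\end{equation*}
and the boundary maps $C_{i,j}$ to $C_{i-2,j+1}$. We denote the corresponding components of the homology by $H_{i,j}(\lie H_n[t]_f)$. For $N=1$, the nonzero components are $H_{i,0}$ and $H_{2n-i,1}$ with $0\le i\le n$ (see \cite{howe,san}). Both are isomorphic to the simple $\lie{sp}(V)$-module $V(\omega_i)$, where $\omega_0=0$ and $\omega_1,\dots,\omega_n$ are the fundamental weights. Their dimension is
\begin{equation*}
d_i=\binom{2n}{i}-\binom{2n}{i-2}.
\end{equation*}

\begin{thm}\label{t:main}
For every $n\ge1$ and $f\in\lie c$, there exists an isomorphism of bigraded $GSp(V)$-modules
\begin{equation*}
H_*(\lie H_n[t]_f)\cong H_*(\lie H_n)^{\otimes N}.
\end{equation*}
In particular, $\lie H_n$ has property M and
\begin{equation*}
\sum_{i,j}\dim H_{i,j}(\lie H_n[t]_N)\,u^iv^j=\Big(\sum_{i=0}^n d_i\,(u^i+u^{2n-i}v)\Big)^N.
\end{equation*}
\endd
\end{thm}

Hence the total dimension is $\binom{2n+2}{n+1}^N$, and the piece with $j$ central factors has dimension $\binom Nj\binom{2n+1}{n}^N$. The case $n=1$, $j\in\{0,N\}$ of the last formula is the theorem of \cite{hw}.

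\subsection{A Theorem in Rank One}

Let $x^+,h,x^-$ be the standard basis of $\lie{sl}_2$ and set $\lie n=\CC x^+$. Let $e_1,e_2$ be the standard basis of $\CC^2$, so that $x^+e_2=e_1$ and $x^+e_1=0$. Equip $\CC^2\otimes\mathcal A$ with the alternating form
\begin{equation*}
\langle u\otimes a,u'\otimes b\rangle=\det(u,u')\,\tau(ab).
\end{equation*}
The vectors $e_1\otimes t^r$ and $e_2\otimes t^*_r$, $0\le r<N$, form a symplectic basis. We use it to make the identifications
\begin{equation}\label{e:triv}
\CC^2\otimes\mathcal A=W\otimes R\qquad\text{and}\qquad \CC^2\otimes A_f=W,
\end{equation}
where $W$ is a fixed symplectic space of dimension $2N$. Set $K=Sp(W)$ and let $\lie k$ be its Lie algebra.

The natural action of $\lie{sl}_2\otimes\mathcal A$ preserves the form, so we get a homomorphism $\lie{sl}_2\otimes\mathcal A\to\lie k\otimes R$. Therefore a finite-dimensional $K$-module $M$ becomes an $\lie{sl}_2[t]_f$-module for each $f$, and $M\otimes R$ becomes an $\lie{sl}_2\otimes\mathcal A$-module. For a subalgebra $\lie a\subseteq\lie{sl}_2$, set
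\begin{equation*}
\mathbf H^j(\lie a,M)=H^j(\lie a\otimes\mathcal A,M\otimes R),
\end{equation*}
computed with $R$-multilinear cochains. This is a finitely generated $R$-module.

\begin{thm}\label{t:rankone}
Let $\lie a$ be either $\lie n$ or $\lie{sl}_2$ and let $M$ be a finite-dimensional $K$-module. For all $j$ and all $f\in\lie c$, the $R$-module $\mathbf H^j(\lie a,M)$ is free and its fiber at $f$ is $H^j(\lie a[t]_f,M)$. In particular, $\dim H^j(\lie a[t]_f,M)$ does not depend on $f$.\endd
\end{thm}

If $f$ has distinct roots, $W$ is the orthogonal sum of the $N$ eigenplanes of $t$, and $\lie{sl}_2[t]_f$ is the corresponding block diagonal subalgebra $\lie{sl}_2^{\oplus N}$ of $\lie k$. Let $\ell(M)$ be the length of $M$ as a module for this subalgebra and let $\ell_0(M)$ be the dimension of its space of invariants. Theorem \ref{t:rankone} and the K\"unneth formula give
\begin{equation}\label{e:dims}
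\begin{aligned}
\sum_j\dim H^j(\lie n[t]_N,M)\,u^j&=\ell(M)\,(1+u)^N,\\
\sum_j\dim H^j(\lie{sl}_2[t]_N,M)\,u^j&=\ell_0(M)\,(1+u^3)^N.
\end{aligned}
\end{equation}
For trivial $M$, the second formula is the known property M for $\lie{sl}_2$.

\subsection{Truncated Weyl Modules in Homology}

Let $\lie g=\lie{sp}(V)=\lie n^-\oplus\lie h\oplus\lie n^+$, where the Borel subalgebra $\lie h\oplus\lie n^+$ stabilizes the span of $p_1,\dots,p_k$ for each $k$. For a dominant weight $\lambda$, the truncated Weyl module $W_N(\lambda)$ is the universal finite-dimensional $\lie g[t]_N$-module generated by a vector of weight $\lambda$ that is killed by $\lie n^+\otimes\CC[t]$ and by $\lie h\otimes t\CC[t]$. The simple root $\alpha_n$ has coefficient $1$ in the highest root of $\lie g$. Hence \cite[Theorem 2.3.2]{fmm} identifies $W_N(N\omega_n)$ with the fusion product $V(\omega_n)^{*N}$. In particular,
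\begin{equation}\label{e:fmm}
\dim W_N(N\omega_n)=d_n^N.
\end{equation}

The algebra $\lie g[t]_N$ acts on $\lie H_n[t]_N$ by derivations, and thus on each component of the homology.

\begin{prop}\label{p:weyl}
The $\lie g[t]_N$-modules $H_{nN,0}(\lie H_n[t]_N)$ and $W_N(N\omega_n)$ are isomorphic.\endd
\end{prop}

Since $H_{n,0}(\lie H_n)=V(\omega_n)$, on this component the tensor power in Theorem \ref{t:main} is realized as a fusion product.

\section{Proofs}\label{s:pf}

\subsection{More About $\mathcal D$-Modules}

We use algebraic $\mathcal D$-modules and identify those on an affine variety with their global sections. The derived direct image under a morphism $\phi$ is denoted by $\phi_+$, and equivariant means strongly equivariant. We need the following standard facts. A general reference is \cite[\S\S1.5, 1.7, 3.2, 11.5, 11.6]{htt}; see also \cite{ko} for (D1) and \cite{bry,hk} for (D2).

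\begin{enumerate}[({D}1)]
\item Let $\phi:Y\to X$ be a smooth morphism of smooth affine varieties, of relative dimension $d$. The relative de Rham cohomology $H^j(\Omega^\bullet_{Y/X})$, with its Gauss--Manin connection, is the $\mathcal D_X$-module $H^{j-d}(\phi_+\mathcal O_Y)$. It is holonomic, and hence has finite length. If $\phi$ is equivariant for a connected algebraic group, so is this module.

\item Let $X$ be a finite-dimensional $K$-module. The Fourier transform $\mathcal M\mapsto\widehat{\mathcal M}$ exchanges linear functions with constant vector fields and is an exact equivalence between holonomic modules on $X$ and on $X^*$. It preserves $K$-equivariance because $K$ is connected and semisimple. If $\mathcal B$ is the flag variety of $K$ and $E\subseteq\mathcal B\times X$ is a vector subbundle, it takes the direct image of $\mathcal O_E$ on $X$ to the direct image of $\mathcal O_{E^\perp}$ on $X^*$.

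\item If $\pi:Y\to X$ is a morphism of smooth varieties and $Z\subseteq X$ is closed, then $R\Gamma_Z\,\pi_+\cong\pi_+R\Gamma_{\pi^{-1}(Z)}$. If $i:Y'\to Y$ is the inclusion of a smooth closed subvariety of codimension $d$, then $R\Gamma_{Y'}\mathcal O_Y\cong i_+\mathcal O_{Y'}[-d]$.

\item Suppose $K$ has finitely many orbits on a closed subset $Z\subseteq X$ and all stabilizers of points of $Z$ are connected. Then the simple equivariant holonomic modules supported on $Z$ are the minimal extensions of the structure sheaves of the orbits.
\end{enumerate}

\subsection{The Exotic Nilpotent Cone}

Consider the $K$-modules
\begin{equation*}
\lie p=\{y\in{\rm End}(W):\langle yw,w'\rangle=\langle w,yw'\rangle\text{ for all }w,w'\}\quad\text{and}\quad\VV=\lie p\oplus W.
\end{equation*}
Since $\lie p\cong\Lambda^2W$, we have
\begin{equation}\label{e:dimV}
\dim\lie p=2N^2-N\qquad\text{and}\qquad\dim\VV=2N^2+N=\dim K.
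\end{equation}
The invariant form ${\rm tr}(yy')+\langle w,w'\rangle$ is nondegenerate and identifies $\VV$ with $\VV^*$.

For $y\in\lie p$, taking a Pfaffian shows that $\det(t-y)$ is the square of a monic polynomial $\chi(y)$ whose coefficients are polynomial in $y$. We obtain a $K$-invariant morphism $\chi:\lie p\to\lie c$, whose $i$-th coordinate $\chi_i$ is homogeneous of degree $i$. We also regard $\chi$ as a map on $\VV$ that ignores the component in $W$. Through $\chi$, every $\mathcal D$-module on $\lie p$ or $\VV$ is an $R$-module. The trace form turns $\chi_i$ into a $K$-invariant differential operator $\chi_i(\partial)$ on $\lie p$ with constant coefficients.

The exotic nilpotent cone is
\begin{equation*}
\lie N=\{(y,w)\in\VV:\chi(y)=t^N\}.
\end{equation*}
Fix a maximal torus and a Borel subgroup $B$ of $K$ containing it. In the usual coordinates, the nonzero weights of $\VV$ are $\pm\varepsilon_i\pm\varepsilon_j$ $(i<j)$ and $\pm\varepsilon_i$. Let $\VV^+$ be the sum of the weight spaces for $\varepsilon_i\pm\varepsilon_j$ $(i<j)$ and $\varepsilon_i$. The zero weight space $\VV^0$ has dimension $N$ and consists of the diagonal elements of $\lie p$. Both $\VV^+$ and $\VV^0\oplus\VV^+$ are $B$-stable, and the action of $K$ defines proper maps
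\begin{equation*}
\mu:\widetilde{\lie N}=K\times^B\VV^+\to\VV\qquad\text{and}\qquad\pi:\widetilde\VV=K\times^B(\VV^0\oplus\VV^+)\to\VV.
\end{equation*}
The following is the geometric form of the exotic Springer correspondence.

\begin{thm}[{Kato \cite{kato}; see also \cite[\S6]{ah}}]\label{t:kato}
The group $K$ has finitely many orbits on $\lie N$, and all stabilizers are connected. The map $\mu$ is a resolution of $\lie N$ and is strictly semismall: for every $v\in\lie N$,
\begin{equation*}
2\dim\mu^{-1}(v)=\dim\lie N-\dim Kv.
\end{equation*}
\hfill\qedsymbol
\end{thm}

Set $\mathcal S=\mu_+\mathcal O_{\widetilde{\lie N}}$. By the decomposition theorem for semismall maps \cite{bm}, $\mathcal S$ is a semisimple module placed in degree zero, and each orbit closure in $\lie N$ is the support of one of its simple summands. Together with (D4), this gives:
\begin{equation}\label{e:summand}
\begin{gathered}
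\text{every simple $K$-equivariant holonomic module}\\
\text{supported on $\lie N$ is a direct summand of $\mathcal S$.}
\end{gathered}
\end{equation}

Let $\lie m=(c_1,\dots,c_N)\subseteq R$ and denote by $H^i_{\lie m}$ the local cohomology functors.

\begin{prop}\label{p:depth}
Let $\mathcal M$ be a $K$-equivariant holonomic module on $\VV$ or on $\lie p$. If $\chi_1(\partial),\dots,\chi_N(\partial)$ act locally nilpotently on $\mathcal M$, then $H^i_{\lie m}(\mathcal M)=0$ for all $i\ne N$.
\end{prop}

\begin{proof}
If $\mathcal M$ is a module on $\lie p$, then $\mathcal M\otimes\CC[W]$ satisfies the hypotheses on $\VV$ and contains $\mathcal M$ as a direct summand over $R$. So we may assume that $\mathcal M$ is a module on $\VV$.

Set $\mathcal G=\pi_+\mathcal O_{\widetilde\VV}$. The annihilator of $\VV^0\oplus\VV^+$ in $\VV$ is $\VV^+$, so (D2) gives $\widehat{\mathcal G}\cong\mathcal S$. In particular, $\mathcal G$ is a module placed in degree zero. We first prove the vanishing for $\mathcal G$.

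Let $v=v^0+v^+\in\VV^0\oplus\VV^+$. A regular dominant cocharacter contracts $v$ to $v^0$, so $\chi(v)=\chi(v^0)$. Since $v^0$ is diagonal, $v$ lies in $\lie N$ if and only if $v^0=0$. Therefore the closed set $\pi^{-1}(\lie N)$ is $\widetilde{\lie N}$, a smooth subvariety of codimension $N$ in $\widetilde\VV$. By (D3),
\begin{equation*}
R\Gamma_{\lie N}\,\mathcal G\cong\pi_+R\Gamma_{\widetilde{\lie N}}\,\mathcal O_{\widetilde\VV}\cong\mathcal S[-N].
\end{equation*}
As $\lie N$ is the zero set of $\chi_1,\dots,\chi_N$, the left-hand side computes $H^*_{\lie m}(\mathcal G)$. Thus $H^i_{\lie m}(\mathcal G)=0$ for $i\ne N$.

Now let $\mathcal L$ be a composition factor of $\mathcal M$. It is equivariant because $K$ is connected. The operators $\chi_i(\partial)$ are locally nilpotent on $\mathcal L$, which means that the functions $\chi_i$ are locally nilpotent on $\widehat{\mathcal L}$. Hence $\widehat{\mathcal L}$ is supported on $\lie N$. By \eqref{e:summand}, it is a direct summand of $\mathcal S\cong\widehat{\mathcal G}$. Therefore $\mathcal L$ is a direct summand of $\mathcal G$, and the vanishing holds for $\mathcal L$. The long exact sequence of local cohomology and induction on the length give it for $\mathcal M$.
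\end{proof}

\subsection{Proof of Theorem \ref{t:rankone}}\label{ss:rankone}

For $f\in\lie c$, let $s(f)\in\lie p$ be multiplication by $t$ on $\CC^2\otimes A_f=W$. By \eqref{e:triv}, $s:\lie c\to\lie p$ is a morphism. The characteristic polynomial of $s(f)$ is $f^2$, so
\begin{equation}\label{e:section}
\chi(s(f))=f.
\end{equation}
Let $w_0=e_1\otimes1$. This is a member of the basis used in \eqref{e:triv}, so it does not depend on $f$. Set
\begin{equation*}
\begin{aligned}
X&=\VV, &\quad v(f)&=(s(f),w_0), &&\quad\text{if }\lie a=\lie n,\\
X&=\lie p, &\quad v(f)&=s(f), &&\quad\text{if }\lie a=\lie{sl}_2.
\end{aligned}
\end{equation*}
In both cases, consider the $K$-equivariant morphism
\begin{equation*}
\phi:Y=K\times\lie c\to X,\qquad (g,f)\mapsto g\cdot v(f),
\end{equation*}
where $K$ acts on $Y$ by left translation.

\begin{lem}\label{l:smooth}
The stabilizer of $v(f)$ in $\lie k$ is $\lie a[t]_f$. The morphism $\phi$ is smooth, and the kernel of its differential at $(1,f)$ is $\lie a[t]_f\oplus0$.
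\end{lem}

\begin{proof}
The endomorphisms of $W$ commuting with $s(f)$ are the elements $\xi$ of $\lie{gl}_2\otimes A_f$. For such $\xi$,
\begin{equation*}
\langle\xi w,w'\rangle+\langle w,\xi w'\rangle=\tau\big({\rm tr}(\xi)\det(w,w')\big),
\end{equation*}
where the trace and the determinant take values in $A_f$. The form $\tau(ab)$ is nondegenerate, so $\xi\in\lie k$ if and only if ${\rm tr}(\xi)=0$. A traceless $\xi$ kills $w_0$ if and only if it lies in $\lie n\otimes A_f$. This proves the first claim.

By \eqref{e:section}, $\chi\circ\phi$ is the projection onto $\lie c$. Hence the kernel of $d\phi$ at $(1,f)$ lies in $\lie k\oplus0$, where it coincides with the stabilizer. The rank of $d\phi$ is therefore $\dim K+N-N\dim\lie a$. By \eqref{e:dimV}, this is $\dim X$ in both cases. By equivariance, $d\phi$ is surjective at every point.
\end{proof}

Let $\mathcal H^j=H^j(\Omega^\bullet_{Y/X})$. By (D1), this is a $K$-equivariant holonomic module on $X$.

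\begin{lem}\label{l:derham}
There is an isomorphism
\begin{equation*}
\mathcal H^j\cong\bigoplus_M M^*\otimes\mathbf H^j(\lie a,M),
\end{equation*}
where $M$ runs over the simple $K$-modules, $K$ acts on the first tensor factor, and $R$ acts on the second.
\end{lem}

\begin{proof}
The Lie algebra $\lie L=\lie a\otimes\mathcal A\subseteq\lie k\otimes R$ is free over $R$. It acts on $\CC[Y]=\CC[K]\otimes R$ by $R$-linear derivations, through left-invariant vector fields. By Lemma \ref{l:smooth} and equivariance, an $R$-basis of $\lie L$ gives a basis of $\ker d\phi$ at each point of $Y$. Hence
\begin{equation*}
\Omega^j_{Y/X}={\rm Hom}_R(\Lambda^j_R\lie L,\CC[K]\otimes R).
\end{equation*}
Under this identification, Cartan's formula for the exterior derivative becomes the Chevalley--Eilenberg differential. It remains to use the decomposition $\CC[K]=\bigoplus_MM^*\otimes M$, in which left translations act on $M^*$ and left-invariant vector fields act on $M$. The two $R$-module structures agree because $\chi\circ\phi$ is the projection onto $\lie c$.
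\end{proof}

\begin{lem}\label{l:grading}
The module $\mathcal H^j$ has a $K$-stable $\mathbb Z$-grading for which $c_i$ has degree $2i$ and $\chi_i(\partial)$ has degree $-2i$.
\end{lem}

\begin{proof}
For $\zeta\in\CC^\times$, set $f_\zeta(t)=\zeta^{2N}f(\zeta^{-2}t)$. The assignment $t\mapsto\zeta^{-2}t$ defines an algebra isomorphism $\theta:A_f\to A_{f_\zeta}$, and $\tau\circ\theta=\zeta^{2-2N}\tau$. It follows that
\begin{equation*}
\theta(t^r)=\zeta^{-2r}t^r\qquad\text{and}\qquad\theta(t_r^*)=\zeta^{2r+2-2N}t_r^*.
\end{equation*}
Thus $\rho(\zeta)=\zeta^{N-1}(1\otimes\theta)$ multiplies $e_1\otimes t^r$ by $\zeta^{N-1-2r}$ and $e_2\otimes t_r^*$ by the inverse scalar. So $\rho$ is a cocharacter of $K$ that does not depend on $f$. By construction,
\begin{equation*}
\rho(\zeta)^{-1}s(f_\zeta)\rho(\zeta)=\zeta^2s(f)\qquad\text{and}\qquad\rho(\zeta)^{-1}w_0=\zeta^{1-N}w_0.
\end{equation*}
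Let $\CC^\times$ act on $Y$ by $\zeta\cdot(g,f)=(g\rho(\zeta)^{-1},f_\zeta)$, on $\lie p$ by the scalar $\zeta^2$, and on $W$ by the scalar $\zeta^{1-N}$. These actions commute with those of $K$, and the last display shows that $\phi$ is equivariant for $K\times\CC^\times$. By (D1), $\mathcal H^j$ acquires a $K$-stable grading in which linear functions on $\lie p$ have degree $2$ and constant vector fields on $\lie p$ have degree $-2$.
\end{proof}

We can now finish the proof of the theorem. It suffices to treat simple $M$. By Lemmas \ref{l:derham} and \ref{l:grading}, each $K$-isotypic component of $\mathcal H^j$ is a finitely generated graded module over the positively graded ring $R$. Its degrees are therefore bounded below. The operators $\chi_i(\partial)$ commute with $K$ and lower the degree, so they act locally nilpotently on $\mathcal H^j$.

Proposition \ref{p:depth} now applies to $\mathcal H^j$. Passing to a direct summand, we get
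\begin{equation*}
H^i_{\lie m}\big(\mathbf H^j(\lie a,M)\big)=0\qquad\text{for all}\qquad i<N.
\end{equation*}
Thus the finitely generated graded $R$-module $\mathbf H^j(\lie a,M)$ is zero or has depth $N$. By the Auslander--Buchsbaum formula, it is free.

Finally, the cochain complex of $\lie a\otimes\mathcal A$ with coefficients in $M\otimes R$ is a bounded complex of free $R$-modules, and all its cohomology modules are free. Such a complex splits, so its cohomology commutes with specialization at any $f\in\lie c$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{t:main}}\label{ss:main}

The next lemma is the inequality that comes from separating the roots of $f$ (cf.\ \cite{han:nil}). It plays the role that \cite[Proposition 3.2.2]{fmm} plays for Weyl modules.

\begin{lem}\label{l:semi}
Let a reductive group $G$ act by automorphisms on a finite-dimensional Lie algebra $\lie l$, and let $f\in\lie c$. Then $H_*(\lie l)^{\otimes N}$ embeds in $H_*(\lie l[t]_f)$ as a graded $G$-module. In particular, they are isomorphic if they have the same dimension.
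\end{lem}

\begin{proof}
The basis $1,t,\dots,t^{N-1}$ identifies the chain spaces of all the algebras $\lie l[t]_f$ with a single graded $G$-module. The boundary commutes with $G$ and depends polynomially on $f$. Hence the multiplicity of a simple $G$-module in $H_i(\lie l[t]_f)$ is upper semicontinuous in $f$. It attains its minimum on a dense open set, which contains polynomials with distinct roots. For these, the multiplicity is given by \eqref{e:kunneth}.
\end{proof}

Fix $f\in\lie c$ and set $E=V\otimes A_f=E_+\oplus E_-$, where
\begin{equation*}
E_+=\bigoplus_k p_k\otimes A_f\qquad\text{and}\qquad E_-=\bigoplus_k q_k\otimes A_f.
\end{equation*}
Equip $E$ with the nondegenerate symmetric form $(\ ,\ )$ for which these $2n$ copies of $A_f$ are orthogonal and each carries the form $\tau(ab)$. For $u\in E$, let $\epsilon(u)$ and $\iota(u)$ be the operators on $\Lambda E$ of exterior multiplication by $u$ and of contraction with $(u,\cdot)$. For $a\in A_f$, set
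\begin{equation*}
L_a=\sum_{k=1}^n\sum_{r=0}^{N-1}\iota(p_k\otimes at^r)\,\iota(q_k\otimes t_r^*).
\end{equation*}
These operators commute with each other. The operator $L_a$ is the contraction with the two-form taking the value $\tau(abb')$ on $(q_k\otimes b)\wedge(p_k\otimes b')$ and vanishing on all other pairs of copies of $A_f$. Since $bb'=\sum_r\tau(t_r^*bb')\,t^r$, the boundary of $\lie H_n[t]_f$ is
\begin{equation*}
\xi\otimes\eta\mapsto\pm\sum_r L_{t_r^*}(\xi)\otimes\big((z\otimes t^r)\wedge\eta\big),
\end{equation*}
with a sign depending only on the degree of $\xi$. Identify $z\otimes A_f$ with the dual of $\lie n[t]_f$ by means of $\tau$. Up to these signs, the boundary is the cochain differential of the abelian Lie algebra $\lie n[t]_f$ with coefficients in $\Lambda E$, where $x^+\otimes a$ acts by $L_a$.

The algebra ${\rm End}(\Lambda E)$ is the Clifford algebra generated by the operators $\epsilon(u)$ and $\iota(u)$. Its relations say that the $\epsilon(u)$ anticommute, the $\iota(u)$ anticommute, and
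\begin{equation*}
\iota(u)\epsilon(u')+\epsilon(u')\iota(u)=(u,u').
\end{equation*}
They are preserved if we interchange $\epsilon(u)$ and $\iota(u)$ for $u\in E_+$ and fix both for $u\in E_-$. Every automorphism of a matrix algebra is inner, so this substitution is conjugation by some $\sigma\in GL(\Lambda E)$. We obtain
\begin{equation}\label{e:sigma}
\sigma L_a\sigma^{-1}=\sum_{k,r}\epsilon(p_k\otimes at^r)\,\iota(q_k\otimes t_r^*).
\end{equation}
This is the derivation of $\Lambda E$ that kills $E_+$ and sends $q_k\otimes b$ to $p_k\otimes ab$.

Identify $E$ with $(\CC^2\otimes A_f)^{\oplus n}=W^{\oplus n}$, letting $p_k,q_k$ correspond to $e_1,e_2$ in the $k$-th copy. Then \eqref{e:sigma} is the action of $x^+\otimes a$ on the $K$-module
\begin{equation*}
M_n=\Lambda(W^{\oplus n}).
\end{equation*}
Therefore $H_*(\lie H_n[t]_f)\cong H^*(\lie n[t]_f,M_n)$. By Theorem \ref{t:rankone}, the dimension of this space does not depend on $f$. By \eqref{e:kunneth}, it equals $\dim H_*(\lie H_n)^{\otimes N}$.

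Lemma \ref{l:semi} now gives an isomorphism of $GSp(V)$-modules preserving the homological degree $i+j$. The center of $GSp(V)$ acts on $H_{i,j}$ with weight $i+2j$, so the isomorphism preserves the bidegree.\hfill\qedsymbol

\subsection{Proof of Proposition \ref{p:weyl}}

We keep the notation of Section \ref{ss:main}, with $f=t^N$. Set $P=H_{nN,0}(\lie H_n[t]_N)$. This is the common kernel of the operators $L_a$ in $\Lambda^{nN}E$. Since $H_{i,0}(\lie H_n)=0$ for $i>n$, Theorem \ref{t:main} gives $\dim P=d_n^N$.

Let $v$ span the line $\Lambda^{nN}E_+\subseteq P$. It has weight $N\omega_n$. The elements of $\lie n^+\otimes\CC[t]$ and $\lie h\otimes t\CC[t]$ preserve $E_+$ and have trace zero on it, so they kill $v$. Thus $v$ generates a quotient of $W_N(N\omega_n)$. By \eqref{e:fmm}, it suffices to show that $v$ generates $P$.

Let $D_\pm$ be the operator on $\Lambda E$ counting the factors from $E_\pm$. Then
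\begin{equation*}
\sigma(D_++D_-)\sigma^{-1}=nN-D_++D_-=nN-h.
\end{equation*}
So $\sigma(P)$ consists of the vectors of $M_n$ killed by $h$ and by $\lie n[t]_N$. Such vectors are also killed by $x^-$, and hence $\sigma(P)$ is the space of $\lie{sl}_2[t]_N$-invariants in $M_n$. The vector $\sigma(v)$ is killed by all contractions, so we may assume $\sigma(v)=1$.

Let $x_{kl}\in\lie g$ be the sum of the elementary maps $p_k\mapsto q_l$ and $p_l\mapsto q_k$. Conjugation by $\sigma$ turns $x_{kl}\otimes t^m$ into multiplication by
\begin{equation*}
\xi_{kl}^m=\sum_r\big((q_l\otimes t^{m+r})\wedge(p_k\otimes t_r^*)+(q_k\otimes t^{m+r})\wedge(p_l\otimes t_r^*)\big).
\end{equation*}
We must show that these elements generate the algebra of invariants. Consider the $K$-invariant tensor
\begin{equation*}
\Omega=\sum_r\big((e_2\otimes t^r)\otimes(e_1\otimes t_r^*)-(e_1\otimes t^r)\otimes(e_2\otimes t_r^*)\big)\in W\otimes W.
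\end{equation*}
For $y\in\lie p$, let $\xi^m_{kl}(y)\in M_n$ be the image of $(y^m\otimes1)\Omega$ when its two factors are placed in the $l$-th and $k$-th copies of $W$. The tensor $\sum_rt^{m+r}\otimes t_r^*$ is symmetric, so $\xi_{kl}^m=\xi_{kl}^m(s(t^N))$.

By the first fundamental theorem for $K$ (see \cite{howe}), every equivariant polynomial map $\lie p\to M_n$ is a linear combination of complete contractions. These are products of traces ${\rm tr}(y^m)$ and of the maps $\xi^m_{kl}(y)$. Hence it is enough to prove that each invariant $\xi\in M_n$ is the value at $s(t^N)$ of an equivariant polynomial map.

By Theorem \ref{t:rankone}, $\xi$ extends to a polynomial family of $\lie{sl}_2[t]_f$-invariants $\xi(f)$, $f\in\lie c$. Consider the smooth map $\phi:K\times\lie c\to\lie p$ of Section \ref{ss:rankone}. Its fibers are cosets of the connected groups $SL_2(A_f)$. The map $(g,f)\mapsto g\,\xi(f)$ is constant on them, so it descends to an equivariant morphism on the open image $\lie p^\circ$ of $\phi$.

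This morphism extends to $\lie p$ because $\lie p\setminus\lie p^\circ$ contains no divisor. Indeed, an irreducible divisor in it would be $K$-stable. As $K$ has no nontrivial characters, it would be the zero set of an invariant polynomial. That polynomial has no zeros on the affine space $s(\lie c)$, so it is constant there. It is then constant on the dense set $\lie p^\circ$, a contradiction.\hfill\qedsymbol

\section{Further Results}\label{s:further}

\subsection{Other Lie Algebras with Property M}

In the following corollary, $(\CC^2)^{\oplus n}$ is an abelian ideal on which $\lie{sl}_2$ acts in the natural way.

\begin{cor}
The following Lie algebras have property M:
\begin{enumerate}[(1)]
\item every nilpotent Lie algebra whose derived algebra has dimension at most $1$;
\item $\lie n\ltimes(\CC^2)^{\oplus n}$, which is the nilradical of the parabolic subalgebra of $\lie{sl}_{n+2}$ with diagonal blocks of sizes $1,1,n$;
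\item $\lie{sl}_2\ltimes(\CC^2)^{\oplus n}$.
\end{enumerate}
\end{cor}

\begin{proof}
An algebra as in (1) is abelian or is the direct sum of a Heisenberg algebra and an abelian one. Abelian algebras have property M, and the K\"unneth formula shows that the property passes to direct sums. So (1) follows from Theorem \ref{t:main}.

For (2) and (3), write $\lie l=\lie a\ltimes(\CC^2)^{\oplus n}$. Then $\lie l[t]_f=\lie a[t]_f\ltimes W^{\oplus n}$, and its cochain complex is that of $\lie a[t]_f$ with coefficients in $M_n^*$. By Theorem \ref{t:rankone}, the dimension of $H_*(\lie l[t]_f)$ does not depend on $f$. We conclude by \eqref{e:kunneth} and Lemma \ref{l:semi}.
\end{proof}

\subsection{Final Remarks}

The hypothesis that the coefficients come from $K$ cannot be dropped from Theorem \ref{t:rankone}. The conclusion fails even for a fusion product of two simple modules.

\begin{ex}
Let $N=2$ and set $x_r=x^+\otimes t^r$. The truncated Weyl module $W_2(2)\cong V(1)*V(1)$ for $\lie{sl}_2$ is generated over $\lie n[t]_2$ by a lowest-weight vector, and
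\begin{equation*}
W_2(2)\cong\CC[x_0,x_1]/(x_0^3,\,x_0x_1,\,x_1^2).
\end{equation*}
The spaces $H^j(\lie n[t]_2,W_2(2))$, $j=0,1,2$, have dimensions $2,3,1$. For the tensor product of two evaluation modules $V(1)$ at distinct points, the dimensions are $1,2,1$. Thus the cohomology jumps although the dimension of the module does not.

On the other hand, $W_2(2)$ is the submodule generated by $(e_1\otimes1)\wedge(e_1\otimes t)$ in the five-dimensional simple summand $M$ of $\Lambda^2W$, and the quotient is trivial. Here $\ell(M)=2$, so \eqref{e:dims} gives the dimensions $2,4,2$. The trivial quotient contributes $1,2,1$, so the excess is removed by a connecting homomorphism from degree $0$ to degree $1$.\endd
\end{ex}

The homology of $\lie H_n[t]_N$ carries a further grading, by powers of $t$, about which property M makes no assertion. The proof of Proposition \ref{p:weyl} shows that on $H_{nN,0}$ it is the grading of the fusion product $V(\omega_n)^{*N}$, shifted by $n\binom N2$. We have not determined it on the other components, and our argument says nothing about the Laplacian eigenvalues studied in \cite{aa}. By Theorem \ref{t:rankone}, finding this grading amounts to finding the degrees of homogeneous bases of the free modules $\mathbf H^j(\lie n,M_n)$.

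\end{document}
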